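\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\bj}{\mathbf j}
\newcommand{\bq}{\mathbf q}
\newcommand{\One}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
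\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1:}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cost}{cost}

\title[Weak solutions of the Landau equation]{Global Existence and Non-uniqueness of Weak Solutions to the Inhomogeneous Landau Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct global nonnegative distributional solutions of the Landau equation on $\T^3\times\R^3$, Coulomb interaction included, for every nonnegative initial datum of finite mass and energy. Neither renormalization nor a defect measure is used, and mass, momentum and energy are conserved locally. Each nonzero datum has infinitely many such solutions. If the datum has finite entropy and is not an equilibrium, this remains true among solutions with strictly decreasing entropy. The proof is a convex integration scheme whose building blocks are packets of free particles that focus for a short time.
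\end{abstract}
\maketitle

\section{Introduction}

Whether a collisional kinetic equation can be solved globally in the sense of distributions, for large data depending on position, is a basic question of the Cauchy theory. The collision operator is quadratic and local in space, while mass, energy and entropy give little more than an $L^1$ bound. For the Boltzmann equation this obstacle led DiPerna and Lions to renormalized solutions~\cite{DL}. For the Landau equation the known global solutions are weaker still, since they satisfy the renormalized equation only up to a defect measure~\cite{V96,AV}. The purpose of this work is to solve the Landau equation itself.

We consider
\begin{equation}\label{eq:L}
 \partial_t f+v\cdot\nabla_x f=Q(f):=\nabla_v\cdot\int_{\R^3}a(v-v_*)\big(f(v_*)\nabla f(v)-f(v)\nabla f(v_*)\big)\dd v_*
\end{equation}
for $x\in\T^3=\R^3/\Z^3$ and $v\in\R^3$, where
\[
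 a(z)=|z|^{\gamma+2}\,\Pi(z),\qquad \Pi(z)=\Id-\hat z\otimes\hat z,\qquad \hat z=z/|z|,\qquad -3\le\gamma\le1 .
\]
The Coulomb case is $\gamma=-3$. The collision term is understood through its usual symmetric weak form (see~\cite{V98}), namely $\int Q(f)\varphi\dd v=\iint f(v)f(v_*)L\varphi\dd v\dd v_*$, where, with $z=v-v_*$,
\begin{equation}\label{def:L}
 L\varphi=\tfrac12\,a(z):\big(\nabla^2\varphi(v)+\nabla^2\varphi(v_*)\big)-2|z|^\gamma z\cdot\big(\nabla\varphi(v)-\nabla\varphi(v_*)\big).
\end{equation}
We have $|L\varphi|\le C|z|^{\gamma+2}\|\nabla^2\varphi\|_\infty$. A weak solution is required to make $f(v)f(v_*)|z|^{\gamma+2}$ integrable in all variables, locally in $t>0$, so that the weak form converges absolutely.

In informal terms, we prove the following.

\begin{thm}
Let $-3\le\gamma\le1$.

\smallskip\noindent
(a) Every nonzero $f_0\ge0$ of finite mass and energy is the initial value of infinitely many global nonnegative weak solutions of~\eqref{eq:L}. They conserve mass, momentum and energy locally, and for $t>0$ they are continuous in time with values in $L^p_{x,v}$ for all $1\le p<3/2$.

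\smallskip\noindent
(b) Suppose that $f_0$ also has finite entropy and is not a global Maxwellian. Then infinitely many of these solutions have strictly decreasing entropy, and infinitely many have constant entropy.

\smallskip\noindent
(c) Every smooth, positive, rapidly decaying function that obeys the five local conservation laws is a strong limit of weak solutions. Moreover, a weak solution can leave a global Maxwellian and return to it in finite time.
\end{thm}

Parts (a) and (b) are made precise in Theorem~\ref{thm:Cauchy}, and part (c) in Theorem~\ref{thm:approx} and Corollary~\ref{cor:loop}.

Classical solutions of~\eqref{eq:L} exist globally near a Maxwellian~\cite{Guo} and, for suitable potentials, near vacuum in the whole space~\cite{Luk}. For large bounded data and soft potentials they exist for a short time~\cite{HST}. Global smooth solutions with large data are known for the homogeneous equation~\cite{GS}, and for the Landau--Fermi--Dirac equation, where the exclusion principle supplies an $L^\infty$ bound~\cite{GH}. For~\eqref{eq:L} with general large data, the best result we know of is Villani's construction of renormalized solutions with a defect measure~\cite{V96}, which builds on~\cite{Lions} and assumes finite entropy. As recalled in~\cite{GGN}, the natural a priori estimates are too weak to produce distributional solutions.

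The closest work in method is that of Gismondi, Golding and Novack~\cite{GGN}, who brought Nash iteration into collisional kinetic theory. They construct nonnegative steady states of the homogeneous isotropic Landau (Krieger--Strain) model. The weak form of the collision operator does not converge absolutely for those states, and the equation is interpreted through mollification. L\"u~\cite{Lu} obtains non-uniqueness for Landau-type equations with an added, specially constructed drift. For hard spheres, non-uniqueness of renormalized solutions of the Boltzmann equation from one particular datum is shown in~\cite{OAI}. None of these results applies to~\eqref{eq:L}.

Our construction depends on the transport term. To see the mechanism, take bump functions $B,F\ge0$ and the free solution
\[
 g(t,x,v)=G\,B\Big(\frac{x-tv}{\ell}\Big)F(v),\qquad \ell\ll1 .
\]
Its particles meet in a region of size $\ell$ in $(t,x)$. Its mass is of order $G\ell^3$, whereas $\iint Q(g)\dd x\dd t=G^2\ell^4q_F(v)$ for a function $q_F$ independent of $G$ and $\ell$. A lattice of such packets can therefore have almost no mass and a collisional effect of order one. We show that positive combinations of the $q_F$ approximate any source compatible with the conservation laws.

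The packets must be taken out of the background and later put back, and meanwhile the background diffuses them. Both effects create errors that are large pointwise. We measure errors in a norm of order $-2$ in $v$. In this norm the diffusion of a packet costs roughly its mass. Creation and removal are also cheap if they occur away from the focusing time, when free transport has turned the oscillation of the lattice in $x$ into an oscillation in $v$.

Several ingredients come from elsewhere. The use of subsolutions, of traceless stresses and of a prescribed profile for a convex quantity follows De Lellis and Sz\'ekelyhidi~\cite{DS10,DS13}. Wiedemann~\cite{W} used convex integration to prove existence for arbitrary data for the Euler equations. Concentrated building blocks and temporal correctors are due to~\cite{BV,MS}; see~\cite{CL} for concentration in time and~\cite{BCD} for a scheme that preserves positivity. Norms of negative order, which keep derivatives off the rough factors, were used for the uniqueness of Landau-type equations in~\cite{AGS}.

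We finish by stating the limits of the result. We do not claim that our solutions are renormalized, that they have finite entropy dissipation, or that the exponent $3/2$ is optimal. Thus we do not decide whether the defect measure of~\cite{V96} vanishes, nor the conjecture on renormalized solutions made in~\cite{GGN}. There is also no conflict with uniqueness theorems in stronger classes, such as~\cite{HST,Wang}.

\subsection{Notation}
We write $\cT=\partial_t+v\cdot\nabla_x$, $\br v=(1+|v|^2)^{1/2}$, $p'=p/(p-1)$, and
\[
 \|f\|_{L^p_k}=\|\br v^kf\|_{L^p(\T^3\times\R^3)},\qquad
 \cH(f)=\iint f\log f\dd x\dd v,\qquad
 \cX(I)=\bigcap_{k\ge0}\ \bigcap_{1\le p<3/2}C(I;L^p_k).
\]
The traceless part of a matrix $S$ is $S^\circ$. A function or distribution is \emph{conservative} if its integrals in $v$ against $1,v,|v|^2$ vanish for a.e.\ $(t,x)$. We put $f\otimes g=f(t,x,v)g(t,x,v_*)$. For a function $\Gamma(t,x,v,v_*)$ we define $Q[\Gamma]$ and $\tn\Gamma$ by
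\[
 \br{Q[\Gamma],\varphi}=\iint\Gamma\,L\varphi\dd v\dd v_*,\qquad
 \tn{\Gamma}=\int|\Gamma|\,|v-v_*|^{\gamma+2}\dd v\dd v_*\dd x\dd t .
\]
Thus $Q(f)=Q[f\otimes f]$. A subscript $J$ on a space-time norm restricts it to $t\in J$.

\section{Properties of the stress norm and technical lemmas}

Errors are measured by
\[
 \|E\|_*=\inf\big\{\|R\|_{L^1_{t,x,v}}:\ E=\nabla_v^2:R,\ \ R\text{ symmetric and traceless}\big\}.
\]
The first lemma gives the bounds on this norm that we need. For a function $\Gamma$ as above, set $\Gamma_z(v)=\Gamma(v,v-z)$ and
\[
 [\Gamma]_p=\iiint|z|^{\gamma+2}\,\big\|\br v\br{v-z}\Gamma_z\big\|_{L^p_v}\dd z\dd x\dd t .
\]

\begin{lemma}\label{lem:stress}
Let $1<p<3/2$.

\noindent(a) If $E=S_0+\nabla_v\cdot S_1$ is conservative, then $\|E\|_*\le C_p\|\br v^3(|S_0|+|S_1|)\|_{L^1_{t,x}L^p_v}$.

\noindent(b) $\|Q[\Gamma]\|_*\le C_p[\Gamma]_p$.

\noindent(c) If $\Gamma$ vanishes outside a bounded time interval $J$ and $|\Gamma|\le\Lambda(\br v\br{v_*})^{-7-p'}$, then $[\Gamma]_p\le C_{p,J}\Lambda^{1/p'}\tn\Gamma^{1/p}$.
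\end{lemma}

\begin{proof}
In (a) and (b) the constructions are linear and $(t,x)$ is a parameter. Let $S(v)$ be symmetric, and suppose that $\sigma=\tr S$ has integral zero. Since $\nabla^2:(\nabla^2u)^\circ=\frac23\Delta^2u$, the traceless field
\begin{equation}\label{eq:R}
 R=S^\circ+\tfrac12(\nabla^2\Delta^{-1}\sigma)^\circ
\end{equation}
satisfies $\nabla^2:R=\nabla^2:S$. We claim that
\begin{equation}\label{eq:trace}
 \|R\|_{L^1}\le C_p\|\br vS\|_{L^p}.
\end{equation}
Normalize the norm on the right to $1$. Let $A_0=B_1$ and $A_j=B_{2^j}\setminus B_{2^{j-1}}$ for $j\geq1$. Put $m_j=\sum_{i\ge j}\int_{A_i}\sigma$ and $\omega_j=|B_{2^j}|^{-1}\One_{B_{2^j}}$. Then $m_0=0$ and, since $p'>3$, $|m_j|\le C2^{-j(1-3/p')}$. The functions
\[
 \sigma_j=\sigma\One_{A_j}-m_j\omega_j+m_{j+1}\omega_{j+1}
\]
add up to $\sigma$, have mean zero and support in $B_{2^{j+1}}$, and satisfy $\|\sigma_j\|_p\le C2^{-j}$. The Calder\'on--Zygmund estimate for mean zero functions on a ball \cite[Ch.~III]{Stein} reads $\|\nabla^2\Delta^{-1}\sigma_j\|_1\le C_p2^{3j/p'}\|\sigma_j\|_p$. Summation gives~\eqref{eq:trace}.

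(a) As $E$ annihilates affine functions, Taylor's formula gives
\[
 \br{E,\varphi}=\int_0^1\!\!\int\Sigma_s(v):\nabla^2\varphi(sv)\dd v\dd s,
\]
where $\Sigma_s$ is the symmetric part of $(1-s)S_0\,v\otimes v-S_1\otimes v$. Hence $E=\nabla^2:S$ with $S(v)=\int_0^1s^{-3}\Sigma_s(v/s)\dd s$. We have $\int\tr S=\br{E,|v|^2/2}=0$ and $\|\br vS\|_p\le\int_0^1s^{-3/p'}\|\br v\Sigma_s\|_p\dd s$. Now apply~\eqref{eq:trace}.

(b) The last term of~\eqref{def:L} equals $-2|z|^{\gamma+2}\int_0^1\hat z\otimes\hat z:\nabla^2\varphi(v-sz)\dd s$. Therefore $Q[\Gamma]=\nabla^2:S$ with
\begin{equation}\label{eq:S}
 S(v)=\int|z|^{\gamma+2}\Big(\tfrac12\Pi(z)\big(\Gamma_z(v)+\Gamma_z(v+z)\big)-2\,\hat z\otimes\hat z\int_0^1\Gamma_z(v+sz)\dd s\Big)\dd z .
\end{equation}
Since $\tr\Pi=2$, we have $\int\tr S=0$. Conclude by~\eqref{eq:trace}, Minkowski's inequality and the bound $\br v\le\br{v+sz}\br{v+sz-z}$ for $0\le s\le1$.

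(c) H\"older's inequality for the finite measure $|z|^{\gamma+2}\br z^{-7}\One_J\dd z\dd x\dd t$ yields
\[
 [\Gamma]_p^p\le C\int|z|^{\gamma+2}\br z^{7(p-1)}(\br v\br{v_*})^p|\Gamma|^p\le C\Lambda^{p-1}\tn\Gamma. \qedhere
\]
\end{proof}

Next we describe the sources that packets will produce. A \emph{profile} is a function $0\le F\in C_c^\infty(\R^3)$ such that $|\partial^\alpha F|\le C_{\alpha,\eta}F^{1-\eta}$ for all $\alpha$ and all $0<\eta<1$. The function $e^{-1/(1-|v|^2)}\One_{|v|<1}$ is a profile. The class is stable under sums, positive multiples and affine changes of variables. Put
\[
 q_F=Q\Big[\frac{F\otimes F}{|v-v_*|}\Big],\qquad \cI(F)=\iint F(v)F(v_*)|v-v_*|^{\gamma+1}\dd v\dd v_*<\infty .
\]
An \emph{atom} on an open interval $J$, and its cost, are
\[
 A=\theta(t)\,b(x)^2q_F(v),\qquad \cost(A)=\|\theta\|_{L^1}\|b\|_{L^2}^2\,\cI(F),
\]
where $0\le\theta\in C_c^\infty(J)$, $b\ge0$ is a trigonometric polynomial, and $F$ is a profile.

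\begin{lemma}\label{lem:atoms}
There is $C_0=C_0(\gamma)$ with the following property. If $J$ is a bounded open interval, $\|E\|_{*,J}<\infty$ and $\eps>0$, then there are finitely many atoms $A_l$ on $J$ such that
\[
 \Big\|E-\sum_lA_l\Big\|_{*,J}\le\eps,\qquad \sum_l\cost(A_l)\le C_0\|E\|_{*,J}+\eps .
\]
\end{lemma}

\begin{proof}
Formulas~\eqref{eq:S} and~\eqref{eq:R} give $q_F=\nabla^2:R_F$ with $R_F\in L^1(\R^3)$ traceless. The second term of~\eqref{eq:R} has integral zero, because it is integrable and its Fourier transform is bounded by $C|\hat\sigma|$. Hence
\[
 \int R_F\dd v=M(F):=\iint F(v)F(v_*)|z|^{\gamma+1}(\Id-3\hat z\otimes\hat z)\dd v\dd v_* .
\]
If $F',F''$ are narrow bumps centered at $0$ and $(1,0,0)$, the $(1,1)$ entry of $M(F'+F'')-M(F')-M(F'')$ is negative. So we may fix a profile $F$ with $M(F)\ne0$.

Rotating $F$ by $O$ replaces $M(F)$ with $OM(F)O^T$. The action of $SO(3)$ on traceless symmetric matrices is irreducible, so this orbit spans that space and has mean zero. Thus $0$ is interior to its convex hull. We can therefore choose finitely many rotations $F_i$ of $F$ such that the $M(F_i)$ span and $\sum\pi_iM(F_i)=0$ for some $\pi_i>0$. Adding a large multiple of $|R|\pi_i$ to a linear decomposition of $R$, we write every traceless symmetric matrix as
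\[
 R=\sum_ic_i(R)M(F_i),\qquad 0\le c_i(R)\le C|R|,\qquad c_i\text{ continuous}.
\]

Now let $E=\nabla_v^2:R$ on $J$, with $\|R\|_{L^1}$ close to $\|E\|_{*,J}$. By scaling, the profile $F_{i,\delta,u}=\delta^{-(7+\gamma)/2}F_i((\cdot-u)/\delta)$ satisfies
\[
 \cI(F_{i,\delta,u})=\cI(F),\qquad q_{F_{i,\delta,u}}=\nabla^2:R_{i,\delta}(\cdot-u),\qquad R_{i,\delta}=\delta^{-3}R_{F_i}(\cdot/\delta).
\]
Since $\int R_{i,\delta}=M(F_i)$,
\[
 \sum_i\int c_i(R(t,x,u))\,R_{i,\delta}(v-u)\dd u\longrightarrow R\quad\text{in }L^1_{t,x,v}\text{ as }\delta\to0 .
\]
Fix a small $\delta$. Approximate each $c_i(R)\geq0$ in $L^1$ by a finite sum of functions $\theta(t)b(x)^2|U|^{-1}\One_U(u)$, with $\theta,b$ as in the definition of an atom and $U$ a small cube. By continuity of translations in $L^1$, we may then replace the average of $R_{i,\delta}(v-u)$ over $u\in U$ by its value at the center of $U$. This produces the atoms. Their total cost is as close as we wish to $\cI(F)\sum_i\|c_i(R)\|_{L^1}\le C_0\|R\|_{L^1}$.
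\end{proof}

The conservation laws involve the thirteen moments
\[
 (\rho,\bj,P,\bq)=\int(1,\,v,\,v\otimes v,\,|v|^2v)\,f\dd v .
\]
Indeed, $\cT f$ is conservative exactly when
\begin{equation}\label{eq:cons}
 \partial_t\rho+\nabla_x\cdot\bj=0,\qquad \partial_t\bj+\nabla_x\cdot P=0,\qquad \partial_t\tr P+\nabla_x\cdot\bq=0 .
\end{equation}
The thirteen polynomials are linearly independent on $B_1$. We fix a dual family in $C_c^\infty(B_1)$ and call its members the \emph{dual bumps}. They let us repair small violations of~\eqref{eq:cons}.

\begin{lemma}\label{lem:moments}
Let $e=(e_0,e_1,e_2)\in C_c^\infty(J\times\T^3;\R\times\R^3\times\R)$ have mean zero in $x$. There is $w\in C_c^\infty(J\times\T^3\times B_1)$ with
\[
 \int(1,v,|v|^2)\,\cT w\dd v=-e,\qquad \|w\|_\infty+\|\cT w\|_\infty\le C\|e\|_{C^2_{t,x}} .
\]
\end{lemma}

\begin{proof}
We use the antidivergence of~\cite{DS13}. For a mean zero field $u$ on $\T^3$ and $U=\Delta_x^{-1}u$, the matrix
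\[
 \mathcal Ru=\nabla_xU+(\nabla_xU)^T-\tfrac12(\nabla_x\cdot U)\Id-\tfrac12\nabla_x^2\Delta_x^{-1}\nabla_x\cdot U
\]
is symmetric and traceless, with divergence $u$. Let $w$ be the combination of dual bumps with moments
\begin{equation}\label{eq:repair}
 \rho=0,\qquad \bj=-\nabla_x\Delta_x^{-1}e_0,\qquad P=-\mathcal R(e_1+\partial_t\bj),\qquad \bq=-\nabla_x\Delta_x^{-1}e_2 .
\end{equation}
The operators $\mathcal R$ and $\nabla_x\Delta_x^{-1}$ are convolutions with integrable kernels, which gives the bound.
\end{proof}

The last lemma records the continuity of the entropy.

\begin{lemma}\label{lem:H}
If $f,g\ge0$ have norm at most $\Lambda$ in $L^1_2\cap L^{4/3}$, then $|\cH(f)-\cH(g)|\le C_\Lambda\|f-g\|_{L^1}^{3/16}$.
\end{lemma}

\begin{proof}
Put $d=|f-g|$. From $|1+\log s|\le C(s^{-1/4}+s^{1/6})$ we get $|f\log f-g\log g|\le Cd^{3/4}+Cd(f+g)^{1/6}$. By H\"older's inequality, $\int d^{3/4}\le C\|d\|_{L^1_{3/2}}^{3/4}\le C_\Lambda\|d\|_{L^1}^{3/16}$ and $\int d(f+g)^{1/6}\le C_\Lambda\|d\|_{L^1}^{1/2}$.
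\end{proof}

\section{Focusing Packets}

This section contains the main step of the iteration. We work in the following class.

\begin{definition}\label{def:sub}
Let $I$ be an open interval. A function $f\in C(I;L^1)$ is a \emph{subsolution} if $\cT f$ is conservative, $f$ has a positive essential infimum on each compact subset of $I\times\T^3\times\R^3$, and
\[
 \br v^k(f+|\cT f|)\in L^\infty(J\times\T^3\times\R^3)\qquad\text{for all }k\text{ and all }J\Subset I .
\]
Its \emph{error} is $\cD(f)=\cT f-Q[f\otimes f]$.
\end{definition}

A subsolution belongs to $\cX(I)$, and $\|\cD(f)\|_{*,J}<\infty$ for $J\Subset I$ by Lemma~\ref{lem:stress}. We show that one atom can be removed from the error.

\begin{theorem}\label{thm:step}
Let $f$ be a subsolution on $I$, and let $A=\theta b^2q_F$ be an atom on $J\Subset I$. For any $\eps\in(0,1)$, $1\le p<3/2$ and $k\ge0$ there is $w\in C_c^\infty(J\times\T^3\times\R^3)$ such that $f+w$ is a subsolution and
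\begin{gather}
 w\ge-\eps f,\qquad \sup_t\|w(t)\|_{L^p_k}\le\eps,\label{eq:step1}\\
 \tn{(f+w)\otimes(f+w)-f\otimes f}\le\cost(A)+\eps,\label{eq:step2}\\
 \|\cD(f+w)-\cD(f)+A\|_*\le\eps .\label{eq:step3}
\end{gather}
\end{theorem}

The perturbation has four parts. The first is the lattice of packets minus its local mean. The second records how collisions change each packet. The third compensates for the fact that collisions occur at discrete times. The fourth restores the conservation laws.

\begin{proof}
\step{A single packet}
Fix a radial profile $B$ supported in the unit ball. Put $\beta=B*B$, and normalize $B$ so that $\int_\R\beta(s\omega)\dd s=1$ for $|\omega|=1$. The function
\[
 g(s,y,v)=B(y-sv)F(v),\qquad (s,y,v)\in\R\times\R^3\times\R^3,
\]
solves $(\partial_s+v\cdot\nabla_y)g=0$, and
\begin{equation}\label{eq:gg}
 \iint g\otimes g\dd y\dd s=F(v)F(v_*)\int_\R\beta(sz)\dd s=\frac{F(v)F(v_*)}{|z|}.
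\end{equation}
For $|s|\ge1$, the product $g(s,y,v)g(s,y,v-z)$ vanishes unless $|y|\le C|s|$, $|z|\le2/|s|$ and $|v-y/s|\le1/|s|$. Since $\gamma+2\ge-1$, integration over $(s,y)\in\R\times\R^3$ gives, for $K\ge1$,
\begin{equation}\label{eq:tail}
 [\One_{|s|>K}\,g\otimes g]_{4/3}\le C\int_K^\infty s^{3}s^{-2}s^{-9/4}\dd s\le CK^{-1/4}.
\end{equation}

Let $\zeta\in C_c^\infty(-2K,2K)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $[-K,K]$. Define
\[
 \cP=\zeta(s)Q(g),\qquad q(v)=\iint\cP\dd y\dd s,\qquad
 \cC(s,y,v)=\int_{-\infty}^s\cP(s',y-(s-s')v,v)\dd s' .
\]
We have $Q(g)=(a_{ij}*g)\partial_{ij}g-(a_{ij}*\partial_{ij}g)g$. Thus $\cP$ and $q$ are smooth, compactly supported and conservative. As $B$ and $F$ are profiles, $|\cP|\le C_{K,\eta}g^{1-\eta}$. Since $g$ is constant along characteristics,
\begin{equation}\label{eq:C}
 |\cC|\le C_{K,\eta}\,g^{1-\eta},\qquad 0<\eta<1 .
\end{equation}
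Moreover $(\partial_s+v\cdot\nabla_y)\cC=\cP$ and $\cC=0$ for $s\le-2K$. For $s\ge2K$, $\cC$ is a fixed $C_c^\infty$ function of $(y-sv,v)$.

\step{The parameters}
Fix an integer $m\ge2$ with $p<3m/(2m+1)$. For a large integer $N$ set
\[
 \tau=N^{-m},\qquad \mu=N^{1-m},\qquad \lambda=N^{m+2},\qquad \ell=N^{-2m-2},\qquad G=N^{2m+1}.
\]
These are the lifetime, total mass, inverse spacing, width and height of the packets. They satisfy
\begin{equation}\label{eq:par}
 \lambda\ell=N^{-m},\quad G(\lambda\ell)^3=\mu,\quad G^2(\lambda\ell)^3=\tau/\ell,\quad \mu/\tau=N,\quad \lambda\tau=N^2 .
\end{equation}
We will let $N\to\infty$ with $K$ fixed, so we assume $8K\ell<\tau$ and $4\lambda\ell\le1$. Constants never depend on $N$. They may depend on $K$ unless we say otherwise.

\step{The perturbation}
Take $\chi\in C_c^\infty(-\frac12,\frac12)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac14,\frac14]$. For $n\in\Z$ put $t_n=n\tau$, $\theta_n=\theta(t_n)$ and $\chi_n(t)=\chi((t-t_n)/\tau)$. For a function $U(s,y,v)$, a periodic measure $\nu$ and a periodic function $h$, let
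\[
 U_n[\nu]=\ell^{-3}\int_{\R^3}U\Big(\frac{t-t_n}\ell,\frac{x-x'}\ell,v\Big)\dd\nu(x'),\qquad
 h^\sharp=\lambda^{-3}\sum_{i\in\Z^3}h(i/\lambda)\,\delta_{i/\lambda}.
\]
We identify $h$ with $h\dd x$. Define
\[
 w_1=\mu\sum_n\sqrt{\theta_n}\,\chi_n\,g_n[b^\sharp-b],\qquad
 w_2=\tau\sum_n\theta_n\chi_n\,\cC_n[(b^2)^\sharp-b^2].
\]
Let $Y$ be the solution of
\begin{equation}\label{eq:Y}
 \cT Y=\frac\tau\ell\sum_n\theta_n\cP_n[b^2]-\theta b^2q
\end{equation}
that vanishes for very negative $t$. Fix $\kappa\in C_c^\infty(J)$ equal to $1$ on an open interval containing $\supp\theta$, and put $w_3=\kappa Y$. For large $N$,
\begin{equation}\label{eq:Tw}
 \cT(w_1+w_2+w_3)=\frac\tau\ell\sum_n\theta_n\cP_n[(b^2)^\sharp]-\theta b^2q+E_1+E_2,
\end{equation}
where
\[
 E_1=\kappa'Y,\qquad
 E_2=\sum_n\chi_n'\Big(\mu\sqrt{\theta_n}\,g_n[b^\sharp-b]+\tau\theta_n\,\cC_n[(b^2)^\sharp-b^2]\Big).
\]
The first two terms on the right of~\eqref{eq:Tw} are conservative.

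\step{Estimate of $E_1$}
Integrate~\eqref{eq:Y} along $t\mapsto(t,x+tv,v)$. Once $t>t_n+2K\ell$, the $n$-th term of the sum has contributed
\[
 \tau\theta_n\iint\cP(s,y,v)\,b^2\big(x+t_nv+\ell(sv-y)\big)\dd y\dd s
 =\tau\theta_nb^2(x+t_nv)q(v)+O(\tau\ell).
\]
At a given time at most one term has contributed only in part, and that part is $O(\tau)$. The main terms form a Riemann sum of mesh $\tau$ for the integral of $\theta b^2q$. The same argument applies to $x$-derivatives. Hence $Y$ and its $x$-derivatives are $O(\tau)$.

Near $\supp\kappa'$ we have $\cT Y=0$, so $E_1=O(\tau)$ in $C^2_{t,x}$, uniformly in $v$. Also, the right side of~\eqref{eq:Y} is conservative, so $\iint(1,v,|v|^2)E_1\dd x\dd v=0$.

\step{Estimate of $E_2$}
Each term of $E_2$ is a function of $t$ of size $O(N)$ times
\[
 u=(\nu*Z_\ell)(x-\sigma v,v),\qquad \sigma=t-t_n,\qquad \tau/4\le|\sigma|\le\tau/2 .
\]
Here $Z_\ell(y,v)=\ell^{-3}Z(y/\ell,v)$ with a fixed $Z\in C_c^\infty$, the convolution is in $y$, and $\nu=h^\sharp-h$ with $h=b$ or $b^2$. The measure $\nu$ has total variation at most $2\|h\|_\infty$ on $\T^3$, and $\hat\nu(\xi)=\sum_{i\ne0}\hat h(\xi-\lambda i)$. As $h$ is a trigonometric polynomial, $\hat\nu(\xi)=0$ for $|\xi|<\lambda/2$ when $N$ is large.

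For a polynomial $\psi$,
\[
 \int u\psi\dd v=\sum_{|\xi|\ge\lambda/2}\hat\nu(\xi)e^{2\pi \mathrm i\xi\cdot x}\int\hat Z(\ell\xi,v)\psi(v)e^{-2\pi \mathrm i\sigma\xi\cdot v}\dd v .
\]
The last integral is $O((\tau|\xi|)^{-M})$ for every $M$, by integration by parts. Therefore the moments of $E_2$ have mean zero in $x$, and their $C^2_{t,x}$ norms are at most $C_M\tau^{-3}\lambda^5(\lambda\tau)^{-M}$ for $M>5$. This is $O(\tau)$ for large $M$.

Next, $V=\nabla\Delta^{-1}\nu$ satisfies $\|V\|_{L^1(\T^3)}\le C/\lambda$. Indeed, the multiplier $\xi/|\xi|^2$, smoothly truncated to $|\xi|\ge\lambda/4$, has a kernel of $L^1$ norm at most $C/\lambda$. With $V_1=V*Z_\ell$ we have $\nu*Z_\ell=\nabla_y\cdot V_1$, and so
\[
 u=\sigma^{-1}(\nabla_v\cdot V_1)(x-\sigma v,v)-\sigma^{-1}\nabla_v\cdot\big(V_1(x-\sigma v,v)\big).
\]
Since $\lambda\tau=N^2$, it follows that
\begin{equation}\label{eq:E2}
 E_2=S_0+\nabla_v\cdot S_1,\qquad \|S_j\|_{L^1_{t,x,v}}\le CN^{-1},\qquad \|S_j\|_\infty\le C\ell^{-3},\qquad j=0,1.
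\end{equation}

Let $w_4$ be given by Lemma~\ref{lem:moments} for $e=\int(1,v,|v|^2)(E_1+E_2)\dd v$, and set
\[
 w=w_1+w_2+w_3+w_4 .
\]
Then $|w_4|+|\cT w_4|\le C\tau$, and both $E_1+E_2+\cT w_4$ and $\cT w$ are conservative. All these functions are supported in a compact set $\Omega\subset J\times\T^3\times\R^3$ independent of $N$. Interpolating in~\eqref{eq:E2} and using Lemma~\ref{lem:stress}(a) with an exponent close enough to $1$, we obtain
\begin{equation}\label{eq:lin}
 \|E_1+E_2+\cT w_4\|_*\to0\qquad\text{as }N\to\infty .
\end{equation}

\step{Estimate of $w$}
Put $\alpha_{n,i}=\sqrt{\theta_n}\,b(i/\lambda)$. The part of $w_1$ coming from $b^\sharp$ is
\[
 W=\sum_{n,i}g_{n,i},\qquad g_{n,i}=G\alpha_{n,i}\chi_n\,g\Big(\frac{t-t_n}\ell,\frac{x-i/\lambda}\ell,v\Big)\ge0 .
\]
The $g_{n,i}$ have disjoint supports in $(t,x,v)$. The matching term of $w_2$ is $N^{-1}G\alpha_{n,i}^2\chi_n\cC$, evaluated at the same point. By~\eqref{eq:C} with $\eta=1/(4m+2)$, its absolute value is at most
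\[
 CN^{-1}G^\eta g_{n,i}^{1-\eta}=CN^{-1/2}g_{n,i}^{1-\eta}.
\]
The functions $g_n[b]$ and $\cC_n[b^2]$ are bounded uniformly in $N$, so the remaining parts of $w$ are $O(\mu)$. Consequently
\begin{equation}\label{eq:point}
 |w-W|\le CN^{-1/2}(W+\One_\Omega).
\end{equation}
For large $N$ this gives $w\ge-CN^{-1/2}\One_\Omega\ge-\eps f$, so $f+w$ is a subsolution. In addition,
\[
 \|W(t)\|_{L^1}\le C\mu,\qquad \|W(t)\|_{L^p}\le CG(\lambda\ell)^{3/p}=CN^{2m+1-3m/p}\to0 .
\]
This proves~\eqref{eq:step1}.

\step{Estimate of the quadratic terms}
Write
\[
 (f+w)\otimes(f+w)-f\otimes f=\Gamma_0+\Gamma_1,\qquad \Gamma_0=\sum_{n,i}g_{n,i}\otimes g_{n,i}.
\]
By~\eqref{eq:gg} and the identity $G^2\ell^4=\tau\lambda^{-3}$,
\begin{equation}\label{eq:diag}
 \tn{\Gamma_0}\le\Big(\tau\sum_n\theta_n\Big)\Big(\lambda^{-3}\sum_{i\in(\Z/\lambda\Z)^3}b(i/\lambda)^2\Big)\cI(F)\longrightarrow\cost(A).
\end{equation}
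Packets with different $n$ live at different times. For $\sigma=t-t_n$ with $|\sigma|<\tau/2$,
\[
 0\le\int_{\T^3}(W\otimes W-\Gamma_0)\dd x\le CG^2(\lambda\ell)^3F(v)F(v_*)\sum_{i\ne0}\beta\Big(\frac{i/\lambda-\sigma z}\ell\Big).
\]
Here $|z|\le C$, so $|z|^{\gamma+2}\le C|z|^{-1}$. The $i$-th term confines $z$ to a ball of radius $2\ell/|\sigma|$ on which $|z|\ge|i|/(2\lambda|\sigma|)$. In particular, it vanishes unless $|i|\le C\lambda|\sigma|$. Since
\[
 \sum_{0<|i|\le C\lambda|\sigma|}\frac{\ell^3}{|\sigma|^3}\,\frac{\lambda|\sigma|}{|i|}\le C(\lambda\ell)^3,
\]
we get $\tn{W\otimes W-\Gamma_0}\le CG^2(\lambda\ell)^6=C\mu^2$. Thus $\tn{W\otimes W}\le C$.

The integral $\int(f+\One_\Omega)(v_*)|v-v_*|^{\gamma+2}\dd v_*$ is bounded on $\Omega$. So~\eqref{eq:point} gives
\[
 \tn{f\otimes w+w\otimes f}+\tn{w\otimes w-W\otimes W}\le CN^{-1/2}.
\]
Hence $\tn{\Gamma_1}\le CN^{-1/2}$, which together with~\eqref{eq:diag} proves~\eqref{eq:step2}. We also have $|\Gamma_1|\le C_jG^2(\br v\br{v_*})^{-j}$ for every $j$. Parts (b) and (c) of Lemma~\ref{lem:stress}, with an exponent close enough to $1$, then yield
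\begin{equation}\label{eq:quad}
 \|Q[\Gamma_1]\|_*\to0\qquad\text{as }N\to\infty .
\end{equation}

\step{Conclusion}
By~\eqref{eq:par}, and because $\chi_n=1$ for $|t-t_n|\le2K\ell$,
\[
 Q[\Gamma_0]=\frac\tau\ell\sum_n\theta_n\cP_n[(b^2)^\sharp]+Q[\Gamma_2],\qquad
 \Gamma_2=\sum_{n,i}\Big(1-\zeta\Big(\frac{t-t_n}\ell\Big)\Big)g_{n,i}\otimes g_{n,i}.
\]
Combining this with~\eqref{eq:Tw}, we find
\[
 \cD(f+w)-\cD(f)+A=(E_1+E_2+\cT w_4)-Q[\Gamma_1]-Q[\Gamma_2]+\theta b^2(q_F-q).
\]
By~\eqref{eq:gg}, $q_F-q=Q[\iint(1-\zeta)\,g\otimes g\dd y\dd s]$. Lemma~\ref{lem:stress}(b), \eqref{eq:tail} and the summation used in~\eqref{eq:diag} bound the $\|\cdot\|_*$ norms of the last two terms by $CK^{-1/4}$, with $C$ independent of both $K$ and $N$. We first choose $K$ large and then $N$ large. Then~\eqref{eq:step3} follows from~\eqref{eq:lin} and~\eqref{eq:quad}.
\end{proof}

\begin{corollary}\label{cor:step}
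Let $f$ be a subsolution on $I$ and let $J\Subset I$ be an open interval. For $\eps,p,k$ as above there is $w\in C_c^\infty(J\times\T^3\times\R^3)$ such that $f+w$ is a subsolution, \eqref{eq:step1} holds, and
\[
 \|\cD(f+w)\|_{*,J}\le\eps,\qquad
 \tn{(f+w)\otimes(f+w)-f\otimes f}\le C_0\|\cD(f)\|_{*,J}+\eps .
\]
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:atoms} to $\cD(f)$. Remove the finitely many atoms one after another by Theorem~\ref{thm:step}, with sufficiently small tolerances.
\end{proof}

\section{Weak Solutions near a Subsolution}

We now pass from subsolutions to exact solutions, in the following sense.

\begin{definition}\label{def:weak}
A \emph{weak solution} of~\eqref{eq:L} on an open interval $I$ is a nonnegative $f\in\cX(I)$ such that $\tn{f\otimes f}_J<\infty$ for all $J\Subset I$, and
\[
 \int f\,\cT\varphi\dd v\dd x\dd t+\int(f\otimes f)\,L\varphi\dd v\dd v_*\dd x\dd t=0
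\]
for all $\varphi\in C_c^\infty(I\times\T^3\times\R^3)$.
\end{definition}

Every weak solution satisfies~\eqref{eq:cons}. To see this, test with $\phi(t,x)\psi(v)\chi_0(v/\Lambda)$, where $\psi\in\{1,v_i,|v|^2\}$ and $\chi_0$ is a smooth cutoff with $0\le\chi_0\le1$ and $\chi_0=1$ on $B_1$. As $\Lambda\to\infty$, the Hessians in $v$ stay bounded and $L\varphi\to0$ pointwise, so dominated convergence applies.

Let $\bar f$ be a subsolution on $I$. Cut $I$, at a locally finite set of points, into open intervals $J_i\Subset I$. Let $\eps:I\to(0,\infty)$ be continuous and let $k\ge0$.

\begin{theorem}\label{thm:approx}
For each $1\le p<3/2$ there is a weak solution $f\ge\bar f/2$ on $I$ with $\|f(t)-\bar f(t)\|_{L^p_k}\le\eps(t)$ for all $t$. It equals $\bar f$ at the endpoints of all the $J_i$, and on every $J_i$ where $\cD(\bar f)=0$.
\end{theorem}

\begin{theorem}\label{thm:entropy}
Let $H:I\to\R$ be continuous, with $H(t)>\cH(\bar f(t))$ for all $t$. There is a weak solution $f\ge\bar f/2$ on $I$ with $\cH(f(t))=H(t)$ and $\|f(t)-\bar f(t)\|_{L^1_k}\le\eps(t)$ for all $t$.
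\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Take $p_n\uparrow3/2$ with $p_n\geq p$, and start from $f^0=\bar f$. We obtain $f^n$ from $f^{n-1}$ by applying Corollary~\ref{cor:step} on each $J_i$, with the norm $L^{p_n}_{k+n+2}$. On intervals where the error is zero we do nothing. Each $f^n$ is a subsolution, since this property is local in time.

On $J_i$ the difference $f^{n-1}-\bar f$ is bounded with bounded support, so $f^{n-1}\le C_{n,i}\bar f$ there. Small enough tolerances therefore ensure that, on $J_i$,
\[
 f^n-f^{n-1}\ge-2^{-n-3}\bar f,\qquad
 \sup_{J_i}\|f^n-f^{n-1}\|_{L^{p_n}_{k+n+2}}\le c_i2^{-n},\qquad
 \|\cD(f^n)\|_{*,J_i}\le2^{-n},
\]
with $c_i>0$ as small as we like, and
\begin{equation}\label{eq:Cauchy}
 \tn{f^n\otimes f^n-f^{n-1}\otimes f^{n-1}}_{J_i}\le C_0\|\cD(f^{n-1})\|_{*,J_i}+2^{-n}.
\end{equation}
By H\"older's inequality, $f^n$ converges locally uniformly in $t$ in each of the norms defining $\cX(I)$. The limit $f$ satisfies the stated bounds and agrees with $\bar f$ where claimed.

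By~\eqref{eq:Cauchy}, $f^n\otimes f^n$ is Cauchy for $\tn\cdot_{J_i}$. Its limit is $f\otimes f$, because a subsequence of $f^n$ converges a.e. Hence $\cD(f^n)\to\cD(f)$ in the sense of distributions on $I\times\T^3\times\R^3$. Since also $\cD(f^n)\to0$, the function $f$ is a weak solution.
\end{proof}

From now on fix a nonzero $\psi\in C_c^\infty(B_1)$ with $0\le\psi\le1$. All thirteen moments of a function $\Delta_v^2u$ vanish when $u$ has compact support.

\begin{corollary}\label{cor:loop}
For every global Maxwellian $M(v)$ there is a weak solution on $\R$ with $f(t)=M$ for $t\notin(0,1)$ and $\cH(f(1/2))>\cH(M)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:approx} with $J_i=(i,i+1)$ to $\bar f=M+\kappa(t)\Delta_v^2\psi$, where $\kappa\in C_c^\infty(0,1)$ is small and $\kappa(1/2)\ne0$. For small $\eps$ we get $f(1/2)\ne M$. The two functions have the same mass, momentum and energy, and $M$ is the only minimizer of $\cH$ under these constraints.
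\end{proof}

Theorem~\ref{thm:entropy} needs a second kind of perturbation, which raises the entropy by an oscillation in $v$.

\begin{lemma}\label{lem:raise}
Let $f$ be a subsolution with $f\ge4\alpha(t)$ for $|v|\le1$, where $\alpha:I\to(0,1]$ is smooth. Let $H$ and $\eps>0$ be continuous on $I$, and suppose $d:=H-\cH(f)>0$. There is a smooth $w(t,v)$, supported in $|v|\le1$ and with zero mass, such that $f+w$ is a subsolution and, for all $t$,
\[
 0<H-\cH(f+w)<\eps,\qquad w\ge-2\alpha,\qquad \|w\|_{L^1_v}\le C\alpha .
\]
Moreover $\|\cT w\|_{*,J}\le\int_J\eps\dd t$ for all $J\Subset I$, and $\|w(t)\|_\infty\le C\sqrt{d(t)}$ whenever $d(t)\le c\,\alpha(t)^2$. The constants $c,C>0$ depend only on the total mass of $f$.
\end{lemma}

\begin{proof}
For $0\le r<1$ let $V_r(y)=\sum_{n\ne0}r^{|n|}e^{2\pi \mathrm iny}$, so that $1+V_r>0$ is the Poisson kernel on $\R/\Z$. Set
\[
 \Phi(t,r)=\int_0^1\cH\big(f(t)+\alpha(t)\psi V_r(y)\big)\dd y .
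\]
This function is continuous and $\Phi(t,0)=\cH(f(t))$. It is strictly increasing in $r$, by the semigroup property of the Poisson kernel and Jensen's inequality. It tends to $\infty$ as $r\to1$, since $s\log s$ is superadditive and the entropy of $1+V_r$ diverges. So we can choose a smooth $r(t)\in(0,1)$ with $H-\eps<\Phi(t,r(t))<H$.

For $r\le1/2$ we have $|V_r|\le4r$ and $\int V_r^2\ge2r^2$. Taylor's formula and the Cauchy--Schwarz inequality give
\[
 \Phi(t,r)-\cH(f)\ge\alpha^2r^2\iint\frac{\psi^2}{f+2\alpha}\ge\frac{\alpha^2r^2(\int\psi)^2}{\iint_{|v|\le1}(f+2)}\ge4c\,\alpha^2r^2 .
\]
Thus $d\le c\alpha^2$ implies $r(t)\le1/2$ and $\alpha r\le C\sqrt d$.

Let $U_r$ be the periodic mean zero solution of $U_r''''=V_r$. For a smooth $\delta(t)\in(0,1)$ define
\[
 w=\Delta_v^2\,\Xi,\qquad \Xi=\alpha(t)\,\delta(t)^4\psi(v)\,U_{r(t)}\big(v_1/\delta(t)\big).
\]
Locally uniformly in $t$,
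\[
 w=\alpha\psi V_r(v_1/\delta)+O(\delta),\qquad
 \cT w=\tfrac32\nabla_v^2:(\nabla_v^2\partial_t\Xi)^\circ,\qquad
 \nabla_v^2\partial_t\Xi=O(\delta+|\delta'|).
\]
By periodic averaging, $\cH(f+w)\to\Phi(t,r(t))$ as $\delta\to0$. The convergence is locally uniform in $t$, because $f\in C(I;L^1)$ and $s\log s$ is Lipschitz on the range of values that occur for $|v|\le1$. All the claims therefore hold once $\delta+|\delta'|$ lies below a suitable positive continuous function of $t$. A locally finite sum of small bumps provides such a $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Choose a smooth $\alpha:I\to(0,1]$, small compared with $\eps$, such that $\bar f\ge8\alpha$ for $|v|\le1$. Put $\eps_n=c'4^{-n}\alpha^2$ with $c'$ small. Apply Lemma~\ref{lem:raise} to $\bar f$ to get $f^0$ with $0<H-\cH(f^0)<\eps_1$.

We pass from $f^{n-1}$ to $f^n$ in two moves. First, we perform the $n$-th step in the proof of Theorem~\ref{thm:approx} and call the result $\tilde f^n$. By Lemma~\ref{lem:H} we may choose the tolerances so that $0<H-\cH(\tilde f^n)<\eps_n$ still holds. Second, we apply Lemma~\ref{lem:raise} with $\eps_{n+1}$ to get $f^n=\tilde f^n+w^n$. All iterates have the mass of $\bar f$, so $\|w^n(t)\|_\infty\le2^{-n}\alpha(t)$ if $c'$ is small. The negative parts of all the perturbations add up to at most $3\alpha\One_{|v|\le1}+\bar f/8\le\bar f/2$. In particular the lemma applies at every stage.

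The iterates converge in $\cX(I)$, so they are bounded in $L^{4/3}_8\cap L^1_3$ on each $J_i$, uniformly in $n$. Since $w^n$ is supported in $|v|\le1$, the function
\[
 \Gamma=\tilde f^n\otimes w^n+w^n\otimes\tilde f^n+w^n\otimes w^n
\]
satisfies
\[
 \|\br v\br{v-z}\Gamma_z\|_{L^{4/3}_v}\le C2^{-n}\br z^{-7}\big(1+\|\br v^8\tilde f^n\|_{L^{4/3}_v}\big),
 \qquad \tn\Gamma_{J_i}\le C_i2^{-n}.
\]
By Lemma~\ref{lem:stress}(b), $\|\cD(f^n)\|_{*,J_i}\le C_i2^{-n}$. Hence the increments of $f^n\otimes f^n$ are again summable in $\tn\cdot_{J_i}$, and the limit $f$ is a weak solution. Lemma~\ref{lem:H} gives $\cH(f)=H$. Finally, $\|f-\bar f\|_{L^1_k}$ is at most $C_k\alpha$ plus the contribution of the first moves, and so it is at most $\eps$.
\end{proof}

\section{The Cauchy Problem}

We can now treat arbitrary initial data.

\begin{theorem}\label{thm:Cauchy}
Let $-3\le\gamma\le1$ and $0\le f_0\in L^1_2$, $f_0\ne0$. There are infinitely many $f\in C([0,\infty);L^1_2)$ with $f(0)=f_0$ that are weak solutions of~\eqref{eq:L} on $(0,\infty)$. They are positive a.e., satisfy~\eqref{eq:cons}, and keep the total mass, momentum and energy of $f_0$.

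If $\cH(f_0)<\infty$ and $f_0$ is not a global Maxwellian, then $t\mapsto\cH(f(t))$ is continuous and strictly decreasing on $[0,\infty)$ for infinitely many such solutions, and constant for infinitely many others.
\end{theorem}

\begin{remark}
Suppose that $\br v^kf_0$ is bounded for every $k$ and that $f_0$ has a positive lower bound on compact sets. Then $f_0(x-tv,v)$ is a subsolution on $\R$. Theorem~\ref{thm:approx} gives solutions with $f(0)=f_0$ and $\tn{f\otimes f}_{(0,1)}<\infty$.

For general data, integrability up to $t=0$ is impossible. Take $\gamma=-3$ and $f_0=|x|^{-5/2}\One_{|v|\le1}$. By the continuity equation and the energy bound, the ball $|x|<r$ holds mass at least $cr^{1/2}$ for $t\le cr^{5/4}$, and at least half of that mass has speed at most $Cr^{-1/4}$. By the Cauchy--Schwarz inequality, $\tn{f\otimes f}_{(0,1)}\ge cr^{-1/2}$ for all small $r$.
\end{remark}

It remains to find a subsolution that starts from $f_0$. Smoothing the datum and filling its vacuum costs energy. We obtain that energy by first cooling the gas slightly.

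\begin{lemma}\label{lem:start}
For $f_0$ as in Theorem~\ref{thm:Cauchy} there is a subsolution $\bar f$ on $(0,\infty)$ with $\bar f(t)\to f_0$ in $L^1_2$ as $t\to0$. If $\cH(f_0)<\infty$ and $f_0$ is not a global Maxwellian, we can also ensure that
\[
 \cH(\bar f(t))<\cH(f_0)-d(t),\qquad t>0,
\]
for a continuous, strictly increasing function $d$ with $d(0)=0$.
\end{lemma}

\begin{proof}
Let $\mathfrak m=\iint f_0$ and $\mathcal E_0=\iint|v|^2f_0$. Assertions about entropy below refer to the second case of the lemma.

\step{Cooling}
Let $f_s=f_0(x-sv,v)$. Let $M_s^\eta$ be the local Maxwellian with the density and mean velocity of $f_s$, and with $1-\eta$ times its temperature. We set $M^\eta_s=0$ where the density vanishes. Elsewhere the temperature of $f_s$ is positive.

In the second case put $\Theta(s)=\cH(f_0)-\cH(M_s^0)$. This function is bounded, because mass and energy bound $\cH$ from below. By Gibbs' lemma $\Theta(s)\ge0$, with equality only if $f_s=M_s^0$. We claim that equality holds for at most one $s$. This is a form of the classical rigidity of local Maxwellians; compare~\cite{D}.

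Suppose equality holds at $s_1\ne s_2$, and use the coordinates $y_1=x+s_1v$, $y_2=x+s_2v$ on $\R^6$. For a.e.\ value of either coordinate, $f_0$ is zero or a Gaussian in the other. So $\One_{f_0>0}$ depends on neither coordinate, and $f_0>0$ a.e. Then $\log f_0$ is a quadratic polynomial in each coordinate separately. By Fubini's theorem and Lagrange interpolation, it agrees a.e.\ with a polynomial. Being periodic in $x$, it is independent of $x$. Thus $f_0$ is a global Maxwellian, a contradiction.

In the second case let $\eta(s)=1-e^{-\Theta(s)/(3\mathfrak m)}$, so that $\cH(M_s^{\eta(s)})=\cH(f_0)-\Theta(s)/2$. Otherwise let $\eta=1/2$. Define
\[
 h(t)=e^{-t}f_t+\int_0^te^{-s}M_s^{\eta(s)}\big(x-(t-s)v,v\big)\dd s ,
\]
in which each particle undergoes one relaxation of BGK type~\cite{BGK}. Then $h\in C([0,\infty);L^1_2)$ and $h(0)=f_0$. The function $\cT h=e^{-t}(M_t^{\eta(t)}-f_t)$ has zero moments against $1$ and $v$. The energy deficit $\omega(t)=\mathcal E_0-\iint|v|^2h$ is nondecreasing, and positive for $t>0$. By convexity,
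\[
 \cH(h(t))\le\cH(f_0)-2d(t),\qquad d(t)=\frac14\int_0^te^{-s}\Theta(s)\dd s .
\]

\step{Smoothing in $(x,v)$}
Choose $\sigma\in C^\infty(0,\infty)$ with $\sigma(0+)=\sigma'(0+)=0$ and $0<\sigma''\le c_1e^{-t}\min(\omega,1)$. Then $\sigma'^2+\sigma\sigma''\le2c_1^2\omega$, and we fix $c_1$ with $6\mathfrak mc_1^2<1$. Let $\mathcal N_\vartheta$ be the centered Gaussian density on $\R^3$ with covariance $\vartheta\,\Id$, and set
\[
 \mathcal K(t,x,v)=\mathcal N_{\sigma^2}(x)\,\mathcal N_{\sigma\sigma''}\big(v-\tfrac{\sigma'}{\sigma}x\big),\qquad \tilde h=h*_{x,v}\mathcal K .
\]
The density $\mathcal N_{\sigma^2}$ is transported by the velocity $\sigma'x/\sigma$. The acceleration $\sigma''x/\sigma$ of this flow equals $-\sigma\sigma''\nabla\log\mathcal N_{\sigma^2}$. So $\cT\mathcal K$ has zero moments against $1$ and $v$. The same is then true of
\[
 \cT\tilde h=\cT h*\mathcal K+h*\cT\mathcal K .
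\]

For $t>0$ the function $\tilde h$ is continuous and positive. The functions $\tilde h$, $\nabla_x\tilde h$ and $\cT\tilde h$ are bounded locally in $t$. Each $\partial_x^\alpha\tilde h$ is continuous in $(t,x)$ with values in $L^1(\br v^2\dd v)$. Also $\tilde h(t)\to f_0$ in $L^1_2$ as $t\to0$, and $\cH(\tilde h)\le\cH(h)$. The moments $\mathbf U=(\rho,\bj,P)$ of $\tilde h$ belong to $C((0,\infty);C^\infty(\T^3))$ and solve the first two equations of~\eqref{eq:cons}. Finally,
\[
 \mathcal E_0-\int\tr P\dd x=\omega-3\mathfrak m(\sigma'^2+\sigma\sigma'')\in(0,\omega).
\]

\step{Smoothing the moments in $t$}
Let $(\kappa_i)$ be a smooth, locally finite partition of unity on $(0,\infty)$ with compact supports. Let $\mathbf U_i$ be a time mollification of $\mathbf U$ near $\supp\kappa_i$. Then $\sum\kappa_i\mathbf U_i$ solves the two equations up to the smooth errors
\[
 e_0=\sum_i\kappa_i'(\rho_i-\rho),\qquad e_1=\sum_i\kappa_i'(\bj_i-\bj),
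\]
which have mean zero in $x$. Since $\partial_t(\rho_i-\rho)=-\nabla_x\cdot(\bj_i-\bj)$, fine mollification makes $e_0$, $\partial_te_0$ and $e_1$ as small as we wish. We remove these errors by~\eqref{eq:repair}.

Thus, for any continuous $\eps_1(t)>0$, there is a smooth solution $\tilde{\mathbf U}=(\tilde\rho,\tilde\bj,\tilde P)$ of the two equations with $|\tilde{\mathbf U}-\mathbf U|\le\eps_1$. If $\eps_1$ is small, then
\[
 c(t):=\frac13\Big(\mathcal E_0-\int\tr\tilde P\dd x\Big)\in(0,\omega(t)).
\]
Put $\bq=-\nabla_x\Delta_x^{-1}\partial_t(\tr\tilde P+3c)$. The smooth fields
\begin{equation}\label{eq:target}
 (\tilde\rho,\ \tilde\bj,\ \tilde P+c\,\Id,\ \bq)
\end{equation}
solve all of~\eqref{eq:cons}.

\step{Realizing the moments}
Work on $\supp\kappa_i\times\T^3$. Let $h_\Lambda=\chi_0(v/\Lambda)\tilde h$ and $\bq_\Lambda=\int|v|^2v\,h_\Lambda\dd v$. The functions $\br v^2\tilde h(t,x,\cdot)$ form a compact subset of $L^1$, so $\bq_\Lambda=o(\Lambda)$ uniformly as $\Lambda\to\infty$. Take a radial $0\le\psi_0\in C_c^\infty(B_1)$ of integral one. With $\mathbf e_l$ the coordinate vectors, define
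\[
 \tilde h_\Lambda=h_\Lambda+\frac{e^{-|v|^2}}{\Lambda}+\sum_{l=1}^3\sum_\pm\Big(\frac{c}{2\Lambda^2}\pm\frac{(\bq-\bq_\Lambda)_l}{2\Lambda^3}\Big)\psi_0(v\mp\Lambda\mathbf e_l).
\]
For large $\Lambda$ all the coefficients are positive. The thirteen moments of $\tilde h_\Lambda$ converge uniformly to $(\rho,\bj,P+c\,\Id,\bq)$. For each $\Lambda$ they are Lipschitz in $(t,x)$.

Add to $\tilde h_\Lambda$ the combination of dual bumps that turns its moments into~\eqref{eq:target}, and call the result $\bar f_i$. The correction has size at most $C\eps_1+o(1)$, and
\[
 \|\bar f_i-\tilde h\|_{L^1}\le C\eps_1+o(1),\qquad \|\bar f_i-\tilde h\|_{L^1_2}\le C(\omega+\eps_1)+o(1).
\]
Choose $\eps_1$ small on each $\supp\kappa_i$, in terms of $\tilde h$, $\omega$ and $d$ only, and then choose $\Lambda=\Lambda_i$ large. We obtain
\[
 \bar f_i\le\tilde h+1,\qquad \bar f_i\ge\Lambda_i^{-1}e^{-|v|^2},\qquad \|\bar f_i-\tilde h\|_{L^1_2}\le C\omega,
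\]
and, by Lemma~\ref{lem:H}, $\cH(\bar f_i)<\cH(\tilde h)+d$. Both $\bar f_i$ and $\cT\bar f_i$ are bounded with all polynomial weights.

The function $\bar f=\sum\kappa_i\bar f_i$ has the moments~\eqref{eq:target}, so it is a subsolution. It tends to $f_0$ because $\omega(0)=0$. The entropy bound follows from convexity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Cauchy}]
Let $\bar f$ be given by Lemma~\ref{lem:start}, and take $\kappa\in C_c^\infty(0,\infty)$ with $\kappa(1)=1$. For large $j$,
\[
 \bar f^{(j)}=\bar f+2^{-j}\kappa(t)\Delta_v^2\psi
\]
is a subsolution. Apply Theorem~\ref{thm:approx} to it with $p=1$, $k=2$ and $\eps(t)=4^{-j}t$. The resulting weak solution $f^{(j)}$ is positive and tends to $f_0$ in $L^1_2$ as $t\to0$. It satisfies~\eqref{eq:cons}, so it keeps the mass, momentum and energy of $f_0$. The distance $\|f^{(j)}(1)-\bar f(1)\|_{L^1_2}$ is comparable to $2^{-j}$. Hence infinitely many of the $f^{(j)}$ are distinct.

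In the second case, Lemma~\ref{lem:H} shows that $\cH(\bar f^{(j)})<\cH(f_0)-d$ for large $j$. We repeat the argument with Theorem~\ref{thm:entropy}, taking either $H=\cH(f_0)-d$ or $H\equiv\cH(f_0)$.
\end{proof}

\end{document}
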